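\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
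\DeclareMathOperator{\df}{def}

\begin{document}

\title{Ricci-flat rigidity of gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Hitchin, every Einstein metric on the K3 manifold is hyperk\"ahler. We prove a noncompact analogue for gravitational instantons of type ALG, ALG$^*$, ALH and ALH$^*$: every complete Ricci-flat metric on a smooth manifold homeomorphic to one of these is locally hyperk\"ahler. Nothing is assumed about the curvature, the volume growth or the holonomy at infinity. We also show that, up to scaling, the Atiyah--Hitchin metric is the only complete Ricci-flat metric on $S^4\setminus\RP^2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We first fix some terminology.

\begin{definition}
A Ricci-flat metric on an oriented $4$-manifold is \emph{half-flat} if $W^+\equiv0$ or $W^-\equiv0$. Equivalently, its universal cover is hyperk\"ahler.
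\end{definition}

\begin{definition}
A \emph{gravitational instanton} is a complete, noncompact, non-flat hyperk\"ahler $4$-manifold with finite energy, that is, with $\int|\Rm|^2<\infty$.
\end{definition}

Curvature tensors are measured as operators on $\Lambda^2$. For a Ricci-flat metric $g$ of finite energy, the integrals of the Euler form and of the first Pontryagin form are then
\begin{equation}\label{e:ep}
e(g)=\frac1{8\pi^2}\int\big(|W^+|^2+|W^-|^2\big),\qquad
p(g)=\frac1{4\pi^2}\int\big(|W^+|^2-|W^-|^2\big).
\end{equation}
Thus $2e(g)\geq|p(g)|$, with equality exactly when $g$ is half-flat. On a closed manifold $e=\chi$ and $p=3\sigma$. This is how Hitchin showed that the topology of a K3 surface forces any Einstein metric on it to be hyperk\"ahler \cite{Hitchin}.

The subject of this paper is the corresponding question for open manifolds. \emph{If $X$ is homeomorphic to a gravitational instanton, must every complete Ricci-flat metric on $X$ be half-flat?} The difficulty is that $e(g)$ and $p(g)$ now receive contributions from infinity, where the metric is not prescribed.

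Sun--Zhang proved that a gravitational instanton is of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$ \cite[Theorem~1.2]{SZ}. In each case it is the interior of a compact manifold with connected boundary, which we call the \emph{cross-section} of the end.

Most earlier work on the question assumes a condition at infinity. Nakajima treated ALE metrics \cite{Nakajima}, and Dai--Wei treated metrics asymptotic to a fibered boundary or a fibered cusp \cite{DW}. Chen--Li obtained rigidity theorems in the ALF, ALG and ALH cases \cite{CL}. They assume that $|\Rm|\leq K(r)r^{-2}$ with $\int^\infty K(r)r^{-1}dr<\infty$, and that the holonomy of short loops tends to the identity. These hypotheses exclude the ALG$^*$ and ALH$^*$ metrics themselves. They also exclude the Ricci-flat metrics with Kasner ends in \cite{KRWY}, whose cross-section is a torus as in the ALH case.

For $\RR^4$ the question was answered very recently. Chen--Dong did so assuming a torus symmetry \cite{CD}. The preprint \cite{GI} describes the asymptotic geometry of general Ricci-flat instantons, and deduces that a complete Ricci-flat homology $\RR^4$ is Euclidean or Taub--NUT. See also Ozuch \cite{Ozuch} on the relation between energy and topology.

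Here we answer the question for all gravitational instantons with less than cubic volume growth, and for the Atiyah--Hitchin manifold. Our proofs do not use \cite{GI}, and do not determine the asymptotics of the metric. They only require one well-chosen sequence of hypersurfaces going to infinity. The next two subsections contain the precise statements and the plan of the paper.

\subsection{ALG, ALG$^*$, ALH and ALH$^*$ gravitational instantons}

These four types include the Tian--Yau metrics on the complement of a smooth anticanonical curve in a del Pezzo surface \cite{TY}, and Hein's metrics on the complement of a fiber in a rational elliptic surface \cite{Hein}.

\begin{remark}\label{r:types}
In all four cases the cross-section is an infranilmanifold, and its fundamental group determines the type. The cross-section is
\begin{enumerate}
\item a flat manifold other than $T^3$ in the ALG case;
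\item a circle bundle of non-zero degree over a Klein bottle in the ALG$^*$ case;
\item $T^3$ in the ALH case;
\item a circle bundle of non-zero degree over $T^2$ in the ALH$^*$ case.
\end{enumerate}
\end{remark}

Our main result is the following.

\begin{maintheorem}[Rigidity]\label{t:A}
Let $X$ be a smooth $4$-manifold homeomorphic to a gravitational instanton $X_0$ of type \textup{ALG}, \textup{ALG}$^*$, \textup{ALH} or \textup{ALH}$^*$. Then every complete Ricci-flat metric $g$ on $X$ is half-flat and has finite energy. If $X_0$ is simply connected, then $(X,g)$ is a gravitational instanton of the same type as $X_0$.
\end{maintheorem}

This comes from a formula which also applies to manifolds with no hyperk\"ahler metric. In Definition~\ref{d:xi} we attach to each closed oriented infranil $3$-manifold $Y_0$ a number $\xi(Y_0)$, which depends only on its oriented diffeomorphism type.

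\begin{maintheorem}\label{t:B}
Let $X$ be a smooth oriented $4$-manifold, homeomorphic to the interior of a compact manifold whose boundary $Y_0$ is a connected infranilmanifold. Then every complete non-flat Ricci-flat metric on $X$ satisfies
\begin{equation}\label{e:B}
\frac1{2\pi^2}\int_X|W^\pm|^2=2\chi(X)\pm\big(3\sigma(X)+\xi(Y_0)\big).
\end{equation}
\end{maintheorem}

Together with the determination of diffeomorphism types by Chen--Viaclovsky \cite{CV}, this gives obstructions to the existence of complete Ricci-flat metrics.

\begin{maintheorem}\label{t:C}
Let $X_0$ be as in Theorem~\ref{t:A}, with its complex orientation.
\begin{enumerate}
\item If $k\geq1$, no smooth manifold homeomorphic to $X_0\#k\overline{\mathbb{CP}}{}^2$ admits a complete Ricci-flat metric.
\item Suppose that $X_0$ is simply connected and of type \textup{ALG} or \textup{ALG}$^*$. Then a smooth manifold homeomorphic to $X_0$ admits a complete Ricci-flat metric if and only if it is diffeomorphic to $X_0$.
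\end{enumerate}
\end{maintheorem}

In Section~\ref{s:energy} we bound the energy by the second Betti number. In Section~\ref{s:sections} we find the hypersurfaces mentioned above, and in Section~\ref{s:xi} we compute their contribution to $p(g)$. Theorems~\ref{t:A}, \ref{t:B} and \ref{t:C} are proved in Section~\ref{s:infranil}.

\subsection{The Atiyah--Hitchin manifold}

The moduli space of centered $SU(2)$ monopoles of charge two is an ALF gravitational instanton \cite{AH}. It is diffeomorphic to the complement of the Veronese $\RP^2$ in $S^4$, and it is homotopy equivalent to $\RP^2$. Its cross-section is $S^3/Q_8$, where $Q_8$ is the quaternion group.

\begin{maintheorem}\label{t:D}
Let $X$ be a smooth $4$-manifold homeomorphic to the Atiyah--Hitchin manifold. Then every complete Ricci-flat metric on $X$ is isometric to a multiple of the Atiyah--Hitchin metric.
\end{maintheorem}

The proof, given in Section~\ref{s:AH}, needs an additional argument because the cross-section is not aspherical.

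\begin{remark}
We do not settle the question for the remaining ALE and ALF manifolds, such as $T^*S^2$. A spherical cross-section can collapse in ways that contribute differently to $p(g)$, and for $T^*S^2$ some of these are consistent with $2e(g)>|p(g)|$.
\end{remark}

\section{An energy estimate}\label{s:energy}

Throughout this section $(X,g)$ is a complete, connected, noncompact, oriented Ricci-flat $4$-manifold. We fix $x_*\in X$ and set $r=d(x_*,\cdot)$ and $E(t)=\int_{B_t(x_*)}|\Rm|^2$. The letter $C$ denotes universal constants. We will use the $\epsilon$-regularity theorem of Cheeger--Tian.

\begin{theorem}[{\cite[Theorem~0.8]{CT}}]\label{t:CT}
There are universal constants $\epsilon_0,c_0>0$ such that if $\int_{B_s(x)}|\Rm|^2\leq\epsilon_0$, then $|\Rm|\leq c_0s^{-2}$ on $B_{s/2}(x)$.
\end{theorem}

\begin{proposition}\label{p:energy}
If $b_2(X)<\infty$, then $\int_X|\Rm|^2\leq C(1+b_2(X))$, and $|\Rm|=O(r^{-2})$ as $r\to\infty$.
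\end{proposition}

We claim no priority for this statement; compare \cite{GI,Ozuch}. A proof is included to keep the paper self-contained. It adds a Betti number count to the chopping method of \cite{CG91,CT}.

\subsection{Choppings}

Fix $\delta>0$, and define
\[
\rho(x)=\sup\{s\in(0,\delta]:|\Rm|\leq s^{-2}\text{ on }B_s(x)\}.
\]
This function is positive and $1$-Lipschitz. By elliptic regularity, the pullback of $g$ to the ball of radius $\rho(x)/2$ in $T_xX$ is, after rescaling by $\rho(x)^{-2}$, uniformly equivalent to the Euclidean metric and uniformly bounded in every $C^k$.

Choose a maximal set $\{x_i\}$ such that the balls $B_{\rho_i/1000}(x_i)$ are disjoint, where $\rho_i=\rho(x_i)$. The balls $B_i=B_{\rho_i/100}(x_i)$ cover $X$. By the Bishop--Gromov inequality, each $10B_i$ meets a bounded number of the others. We can therefore divide the indices into a bounded number of classes so that the balls $10B_i$ in each class are disjoint. Smoothing Lipschitz cutoffs by means of the exponential map gives functions $\psi_i\geq0$, equal to $1$ on $2B_i$ and supported in $5B_i$, with $|\nabla^k\psi_i|\leq C_k\rho_i^{-k}$. For $\tau>0$, let
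\[
M(\tau)=\#\{i:|r(x_i)-\tau|\leq\rho_i\}.
\]

\begin{lemma}\label{l:chop}
For every $\tau>0$ we have $E(\tau)\leq8\pi^2b_2(X)+CM(\tau)$.
\end{lemma}

\begin{proof}
We start with a consequence of Sard's theorem. Given $\Lambda,a>0$, there is $\eta>0$ with the following property. If $F$ is a function on the ball of radius $2$ in $\RR^4$ with $\|F\|_{C^5}\leq\Lambda$, then there is $|t|\leq a$ such that $|F+t|+|dF|\geq\eta$ on the closed unit ball. Otherwise, a $C^4$ limit of counterexamples would have an interval of critical values.

Let $f_0=\sum\psi_i-\frac12$, where the sum is over those $i$ for which $B_i$ meets $\overline{B_\tau(x_*)}$. We perturb $f_0$ one class at a time, as in \cite{Donaldson}, by adding $\sum t_i\psi_i$ over the indices in that class. At each step we take the $|t_i|$ small enough to retain half of the lower bound for $|f|+\rho|\nabla f|$ already achieved on the earlier classes. Subject to this, we choose $t_i$ by the previous paragraph to obtain a lower bound on $B_i$. After a bounded number of steps we have a function $f$ with
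\begin{equation}\label{e:transverse}
|f-f_0|<\tfrac14,\qquad |f|+\rho|\nabla f|\geq C^{-1},\qquad \rho^k|\nabla^kf|\leq C\quad(k\leq5).
\end{equation}
Then $U=\{f\geq0\}$ is a smooth compact domain containing $B_\tau(x_*)$. On $Y=\partial U$ we have $0<r-\tau<\rho/10$, so at most $M=M(\tau)$ of the balls $B_i$ meet $Y$.

Consider $\hat g=(\sum_i\rho_i\psi_i)^{-2}g$, where the sum is now over all indices. This metric is uniformly equivalent to $\rho^{-2}g$ and has bounded curvature. By \eqref{e:transverse}, $(Y,\hat g)$ has bounded curvature as well. Moreover, the gradient flow of $f$ gives a uniformly Lipschitz retraction onto $Y$ of a neighborhood of definite $\hat g$-width. Hence each $Y\cap B_i$ is covered by a bounded number of intrinsic unit balls of $(Y,\hat g)$. It follows that $\Area_{\hat g}(Y)\leq CM$, and that a maximal $1$-separated subset $\{y_a\}$ of $(Y,\hat g)$ has at most $CM$ points.

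Join $y_a$ to $y_b$ by a minimal geodesic whenever their distance is at most $3$. This gives a graph with at most $CM$ edges. The group $H_1(Y)$ is generated by the cycles of this graph and by the loops of length at most $6$ based at the points $y_a$. For each $a$, these loops generate a group with at most $C$ generators, by Gromov's short basis argument \cite{Gromov}. Therefore $b_0(Y)+b_1(Y)\leq CM$.

The kernel of $H_2(U;\QQ)\to H_2(X;\QQ)$ lies in the radical of the intersection form of $U$, which is the image of $H_2(Y;\QQ)$. Every component of $U$ has non-empty boundary, and $b_2(Y)=b_1(Y)$. So
\[
\chi(U)\leq b_0(U)+b_2(U)\leq b_2(X)+CM.
\]
Finally, the boundary term in the Gauss--Bonnet formula for $(U,g)$ is bounded by
\[
C\int_Y\big(|\Rm||\II|+|\II|^3\big)\leq C\int_Y\rho^{-3}\leq C\Area_{\hat g}(Y)\leq CM.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p:energy}}

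Let $A=\max\{4,2\sqrt{c_0}\}$. Given $0<t<t'\leq2t$, put $h=t'-t$ and $\delta=h/(2A)$. Let $n_k$ be the number of indices with $r(x_i)\leq t+h/2$ and $2^{-k-1}\delta<\rho_i\leq2^{-k}\delta$. The Bishop--Gromov inequality gives $n_k\leq C(2^kt/h)^4$.

If $k\geq1$, then each of the corresponding balls $B_{A\rho_i}(x_i)$ has energy greater than $\epsilon_0$, since otherwise Theorem~\ref{t:CT} would give $\rho(x_i)\geq2\rho_i$. For fixed $k$ these balls lie in $B_{t'}(x_*)$ and have bounded overlap. Thus $n_k\leq CE(t')$ for $k\geq1$. For any $k_0\geq0$ we obtain
\[
\frac4h\int_t^{t+h/4}M(\tau)\,d\tau\leq C\sum_{k\geq0}2^{-k}n_k\leq C\,2^{3k_0}(t/h)^4+C\,2^{-k_0}E(t').
\]
Taking $k_0$ to be a large universal constant, Lemma~\ref{l:chop} yields
\[
E(t)\leq\tfrac1{32}E(t')+C\Big(\frac t{t'-t}\Big)^4+8\pi^2b_2(X).
\]
We iterate this along the radii $t_l=(2-2^{-l})R$. Since $E(2R)$ is finite and $\sum32^{-l}16^l$ converges, we get $E(R)\leq C(1+b_2(X))$ for every $R$. The curvature decay now follows from Theorem~\ref{t:CT}, applied to $B_{r(x)/2}(x)$. \qed

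\section{Hypersurfaces near infinity}\label{s:sections}

In this section $X$ is a smooth oriented $4$-manifold, homeomorphic to the interior of a compact manifold with connected boundary $Y_0$. We fix a closed topological collar $\cC=Y_0\times[0,\infty)$ of the end. The metric $g$ is complete, Ricci-flat and non-flat, and we assume that
\begin{equation}\label{e:collapsed}
\Vol(B_R(x_*))=o(R^4).
\end{equation}
Our goal is to exhaust $X$ by domains whose boundaries have small area and simple topology.

\subsection{The collapsing structure}

Let $R_j\to\infty$ and $g_j=R_j^{-2}g$, and suppose that $(X,g_j,x_*)$ converges to an asymptotic cone $(Z,o)$. We write $Z^*=Z\setminus\{o\}$, and we also use $r$ for the distance to $o$. By Proposition~\ref{p:energy} and \eqref{e:collapsed}, the sequence collapses over $Z^*$ with local bounds on all derivatives of the curvature.

We need the following form of the structure theory of Fukaya and Cheeger--Fukaya--Gromov; see \cite{Fukaya} and \cite[Sections~2--4 and~8]{CFG}. The fact that $d$ is the same at all points follows from \cite{CN}.

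\begin{theorem}\label{t:CFG}
After passing to a subsequence, there is $d=\dim Z\in\{1,2,3\}$ such that the following statements hold, uniformly over compact subsets of $Z^*$.
\begin{enumerate}
\item If $z_j\to z\in Z^*$, then the pullbacks of $g_j$ to a small ball in $T_{z_j}X$ subconverge smoothly to a Ricci-flat ball $\tilde B$. A neighborhood of $z$ is the quotient of $\tilde B$ by a local group of isometries, whose Lie algebra $\fg$ is nilpotent of dimension $4-d$. All orbits have positive dimension, and generic orbits have dimension $4-d$.
\item There are proper continuous Gromov--Hausdorff approximations $\pi_j$ from open sets $\Omega_j\subset X$ onto annuli exhausting $Z^*$. On $\Omega_j$ there is a metric $g_j'$, with $g_j'-g_j\to0$ in every $C^k$, and a locally constant sheaf $\fn_j$ of nilpotent Lie algebras of $g_j'$-Killing fields.
\item The fibers of $\pi_j$ are the orbits of $\fn_j$. They are infranilmanifolds whose intrinsic diameters tend to zero, and they have the same dimensions as the corresponding orbits in $\tilde B$.
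\item The lifts of $\fn_j$ converge smoothly to $\fg$. If $\phi$ is a function on $Z^*$ which is \emph{smooth}, in the sense that its lifts to the balls $\tilde B$ are smooth, then $\phi\circ\pi_j$ is smooth and its lifts converge smoothly to those of $\phi$.
\end{enumerate}
\end{theorem}

\begin{definition}
A \emph{wall} is a compact connected component $\Sigma$ of a regular level set of a smooth function on an open subset of $Z^*$.
\end{definition}

For large $j$, the set $Y_j=\pi_j^{-1}(\Sigma)$ is a closed, connected, two-sided hypersurface, invariant under $\fn_j$. With respect to $g_j$ it has bounded diameter and bounded second fundamental form, and its area tends to zero.

For large $j$ it also lies in $\cC$. Since $H_3(\cC)\to H_3(X)$ is zero, $Y_j$ bounds a compact domain $U_j$. We let $V_j$ be the closure of $X\setminus U_j$.

We call $\Sigma$ \emph{essential} if $x_*\in U_j$ for infinitely many $j$, and we then pass to such a subsequence. In that case the domains $U_j$ eventually contain every compact set. The boundary term in the Gauss--Bonnet formula tends to zero, so for large $j$
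\begin{equation}\label{e:GB}
\chi(U_j)=e(g)>0.
\end{equation}
Also, $W_j=U_j\cap\cC$ is a compact cobordism from $Y_0$ to $Y_j$. Hence the projection $q_j:Y_j\to Y_0$ has degree one, and in particular it is surjective on fundamental groups.

\begin{lemma}\label{l:essential}
Every annulus $\{s<r<2s\}\subset Z$ contains an essential wall.
\end{lemma}

\begin{proof}
Take a smooth function $\phi$ which equals $0$ near $\{r\leq s\}$ and $1$ near $\{r\geq2s\}$, and a regular value $c\in(0,1)$. Extend $\phi\circ\pi_j$ to $X$ by these constants. The set $\{\phi\circ\pi_j\leq c\}$ is a compact domain containing $x_*$. Modulo $2$, its indicator function is the sum of those of the compact domains bounded by its boundary components. So one of these domains contains $x_*$. The level set $\{\phi=c\}$ has finitely many components, and the lemma follows.
\end{proof}

\subsection{Three-dimensional asymptotic cones}

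Suppose that $d=3$. Then $Z^*$ is a Riemannian orbifold and $\pi_j$ is a Seifert fibration. A local group acts freely on a circle and preserves the orientation of $X$, so it is a cyclic group of rotations. A wall is then a closed $2$-orbifold with only cone points.

By O'Neill's formula, the sectional curvature of $Z^*$ is at least $-Cr^{-2}$. On a Ricci-flat $4$-manifold, the sectional curvatures of the three planes spanned by an orthonormal triple add up to zero. So the same formula shows that $Z^*$ has nonnegative scalar curvature.

\begin{proposition}\label{p:sphere}
If all asymptotic cones of $X$ have dimension $3$, then $Z$ contains an essential wall with positive orbifold Euler characteristic.
\end{proposition}

The proof uses level sets of a harmonic function, in the manner of Stern \cite{Stern} and Munteanu--Wang \cite{MW}.

\begin{proof}
\emph{Step 1: the geometry of $Z$.} Any limit of rescalings of $(Z,o)$ is an asymptotic cone of $X$, so it has dimension $3$. This has two consequences.

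First, $\Vol(B_{r(x)/10}(x))\geq c\,r(x)^3$ for all $x\in Z^*$. Otherwise some sequence of these balls would collapse after rescaling, with curvature bounded below, and the limit would have dimension at most $2$; see \cite{BGP}.

Second, $Z$ has one end. Otherwise $Z$ is the product of $\RR$ with a compact space by \cite{ChCo}, and then $\RR$ is an asymptotic cone of $X$.

For any wall $\Sigma$, the sets $U_j$ and $V_j$ subconverge to closed sets which cover $Z$ and meet exactly in $\Sigma$. So $Z\setminus\Sigma$ has two components. The limit of $V_j$ is unbounded, and therefore the other component is bounded. The wall is essential if and only if the bounded component contains $o$.

The Harnack inequality and the mean value inequality under a lower curvature bound hold on orbifolds, with the usual proofs. If $v$ is harmonic, then $\Delta|\nabla v|\geq-Cr^{-2}|\nabla v|$. Hence, if $v$ is positive and harmonic on an open set containing $B_{r(x)/2}(x)$, the volume bound gives
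\begin{equation}\label{e:mean}
|\nabla v|^m(x)\leq C\,r(x)^{-3}\int_{\{v\leq Cv(x)\}}|\nabla v|^m,\qquad m=2,3.
\end{equation}

\emph{Step 2: a harmonic function.} Choose essential walls $\Sigma_k\subset\{4^k<r<2\cdot4^k\}$ for $k\geq0$. Their bounded sides $D_k$ are nested and exhaust $Z$. Let $v_k$ be harmonic on $D_k\setminus\overline{D_0}$, zero on $\Sigma_0$, constant on $\Sigma_k$, and normalized by $\max_{\Sigma_1}v_k=1$.

A subsequence converges to a positive harmonic function $v$ on $Z\setminus\overline{D_0}$. The fluxes of $v_k$ through $\Sigma_0$ are bounded, so $\int_{\{v\leq t\}}|\nabla v|^2\leq Ct$. By \eqref{e:mean}, $|\nabla\sqrt v|\leq Cr^{-3/2}$ for large $r$.

Thus $v$ has a finite limit $v_\infty$ along a fixed ray $\gamma$ from $o$. Each $\Sigma_k$ is connected, meets $\gamma$, and is covered by a bounded number of balls of radius $4^k/10$. So the oscillation of $\sqrt v$ on $\Sigma_k$ tends to zero. By the maximum principle, $v\to v_\infty$ at infinity, and $u=1-v/v_\infty$ is a proper map from $Z\setminus\overline{D_0}$ to $(0,1)$.

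The flux $\Phi=\int_{\{u=t\}}|\nabla u|$ is independent of $t$, so $\int_{\{u\leq t\}}|\nabla u|^2=\Phi t$. Applying \eqref{e:mean} again and integrating from infinity gives, for large $r$ and $s$,
\begin{equation}\label{e:upper}
|\nabla u|^2\leq Cr^{-3}u,\qquad u(\gamma(s))\leq Cs^{-1}.
\end{equation}
Every component of a regular level set of $u$ is an essential wall. If not, its bounded side would be disjoint from $\overline{D_0}$, and $u$ would be constant there.

\emph{Step 3: convexity.} Suppose that every essential wall has nonpositive Euler characteristic. Put $h=|\nabla u|$ and $F(t)=\int_{\{u=t\}}h^2$. Let $\kappa$ be the Gauss curvature of a regular level set. The Bochner formula, the Gauss equation and the refined Kato inequality give
\[
\frac{\Delta h}h=\frac{|\nabla^2u|^2}{2h^2}+\frac{\mathrm{scal}}2-\kappa\geq\frac34\,\frac{|\nabla h|^2}{h^2}-\kappa.
\]
At a regular value, $F'(t)=\int_{\{u=t\}}\partial_\nu h$, where $\nu=\nabla u/h$. By the Gauss--Bonnet theorem and the Cauchy--Schwarz inequality,
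\[
\int_{\{u=t\}}\frac{\Delta h}h\geq\frac34\,\frac{F'(t)^2}{F(t)}.
\]

Locally $\Delta h\geq-Ch$ in the sense of distributions, so $\Delta h$ is a measure. The preimage of the set of critical values is null for $h\,d\!\Vol$, by Sard's theorem and the coarea formula. Hence $\Delta h$ is nonnegative on this preimage. For $0\leq\varphi\in C_c^\infty(0,1)$ it follows that
\[
\int\varphi''F\,dt=\int h\,\Delta\varphi(u)=\int\varphi(u)\,\Delta h\geq\frac34\int\varphi\,\frac{F'^2}F\,dt.
\]
So $F$ extends to a convex function, and $(F+\epsilon)^{1/4}$ is convex for every $\epsilon>0$. Therefore $F^{1/4}$ is convex.

By \eqref{e:upper}, $F(t)\leq\Phi\max_{\{u=t\}}h\to0$ as $t\to0$. Convexity then gives $F(t)\leq Ct^4$ for small $t$, and so $\int_{\{u\leq t\}}h^3\leq Ct^5$. Now \eqref{e:mean} with $m=3$ reads $|\nabla u^{-2/3}|\leq Cr^{-1}$. Thus $u(\gamma(s))^{-2/3}\leq C\log s$ for large $s$, which contradicts \eqref{e:upper}.
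\end{proof}

\subsection{Topology of the hypersurfaces}

Let
\begin{equation}\label{e:K}
\cK=\big(\RR^2/\ZZ^2\times[-1,1]\big)\big/\big((x,y,t)\sim(x+\tfrac12,-y,-t)\big)
\end{equation}
be the orientable interval bundle over the Klein bottle.

\begin{proposition}\label{p:types}
The cone $Z$ and the essential wall $\Sigma$ can be chosen so that one of the following holds for all $j$ in a subsequence.
\begin{enumerate}
\item[(a)] $d=1$, and $Y_j$ is a single orbit.
\item[(b)] $d=2$, and $Y_j$ is a torus bundle over a circle whose fibers are orbits.
\item[(c)] $d=2$, and $Y_j$ is a union of two copies of $\cK$ along an orbit.
\item[(d)] $d=2$, and $Y_j$ is the union along an orbit of a solid torus with either $\cK$ or another solid torus.
\item[(e)] $d=3$, and $Y_j$ is Seifert fibered by orbits, over an orbifold with finite fundamental group.
\end{enumerate}
In cases \textup{(a)--(c)}, $Y_j$ is aspherical and $\pi_1(Y_j)$ is torsion-free and polycyclic of Hirsch length $3$. In cases \textup{(d)} and \textup{(e)}, $\pi_1(Y_j)$ is virtually cyclic. Except in case \textup{(d)}, there is a constant $C$ independent of $j$ such that every local section $K$ of $\fn_j$ satisfies
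\begin{equation}\label{e:bounded}
|\nabla K|_{g_j'}\leq C|K|_{g_j'}\quad\text{along }Y_j.
\end{equation}
\end{proposition}

\begin{proof}
If some asymptotic cone has $d\leq2$, choose it, with any essential wall. Otherwise use Proposition~\ref{p:sphere}, which gives (e).

If $d=1$ we have (a). If $d=2$, the generic orbits in $Y_j$ are two-sided tori. Every other orbit is a circle or a one-sided Klein bottle, and its invariant neighborhood in $Y_j$ is a solid torus or $\cK$, with the standard local torus action. The orbit space is a circle or an interval, which gives (b), (c) or (d).

The assertions about $\pi_1$ are immediate from these descriptions. In case (a), note that the holonomy group embeds in $GL_3(\ZZ)$ and is finite, hence solvable.

Suppose that \eqref{e:bounded} fails along a subsequence. After normalization, the lifted fields subconverge to a non-zero element of $\fg$ which vanishes at a point over $\Sigma$. The corresponding orbit in $Y_j$ has dimension less than $4-d$, and this happens only in case (d).
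\end{proof}

\section{The Pontryagin integral}\label{s:xi}

We now express $p(g)$ in terms of the hypersurfaces $Y_j$. The invariants below are versions of the eta invariant and its covering defect \cite{APS}. Limits of eta invariants under collapse were studied by Cheeger--Gromov \cite{CG85}, and Rong proved their topological invariance for a large class of collapsing $3$-manifolds \cite{Rong}. We derive directly the few facts that we need.

\subsection{A boundary invariant}

Let $Y$ be a closed oriented $3$-manifold, and let $D$ be a connection on $TY\oplus\RR$. Choose a compact oriented $N$ with $\partial N=Y$, and a connection $\bar D$ on $TN$ which restricts to $D$. Set
\[
\xi(Y,D)=\int_Np_1(\bar D)-3\sigma(N).
\]
By the signature theorem and Novikov additivity, this does not depend on $N$ or $\bar D$. If $R_t$ denotes the curvature of $D+tA$, then
\begin{equation}\label{e:transgression}
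\xi(Y,D+A)-\xi(Y,D)=-\frac1{4\pi^2}\int_0^1\!\!\int_Y\tr(A\wedge R_t)\,dt.
\end{equation}
In particular, for a covering $\hat Y\to Y$ of finite degree $k$, the number
\[
\df(\hat Y/Y)=\xi(\hat Y,\hat D)-k\,\xi(Y,D)
\]
is independent of $D$. Here $\hat D$ is the pullback of $D$.

By a \emph{flow} on $Y$ we mean a nowhere vanishing vector field $K$, defined up to sign, which is Killing for some metric. A connection $D$ is \emph{adapted} to $K$ if it is $K$-invariant and $D_K=\mathcal L_K$. For example, if $\nabla$ is the Levi-Civita connection of a $K$-invariant metric on a collar of $Y$, then
\begin{equation}\label{e:adapted}
\nabla-|K|^{-2}K^\flat\otimes\nabla K
\end{equation}
restricts to an adapted connection.

For two adapted connections, both $A$ and $R_t$ in \eqref{e:transgression} are annihilated by contraction with $K$. The integrand is then zero. So all adapted connections give the same number, which we denote by $\xi(Y,K)$.

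Suppose that $K$ extends to a Killing field on $N$, again up to sign. Away from its zeros, the Pontryagin form of \eqref{e:adapted} vanishes. The residue formula of Bott and Baum--Cheeger \cite{Bott,BC} therefore gives
\begin{equation}\label{e:residue}
\xi(Y,K)=\sum_x\big(\lambda_x+\lambda_x^{-1}\big)+\sum_FF\cdot F-3\sigma(N).
\end{equation}
Here $x$ runs over the isolated zeros, and $\lambda_x\in\RR\setminus\{0\}$ is the ratio of the two rotation speeds at $x$. The second sum is over the surfaces of zeros, and $F\cdot F$ is the normal Euler number. If the sign of $K$ cannot be fixed globally, the formula for $\int_Np_1$ is obtained on a double cover.

\begin{lemma}\label{l:limit}
In the setting of Section~\ref{s:sections}, let $\hat Y_j\to Y_j$ be coverings of a fixed degree $k$. Let $K_j$ be flows on $\hat Y_j$ which are locally lifts of sections of $\fn_j$ and satisfy \eqref{e:bounded}. Then
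\[
p(g)=\lim_{j\to\infty}\Big(3\sigma(U_j)+\frac{\xi(\hat Y_j,K_j)-\df(\hat Y_j/Y_j)}k\Big).
\]
\end{lemma}

\begin{proof}
Identify $TX|_{Y_j}$ with $TY_j\oplus\RR$ using the $g_j'$-unit normal, which is invariant under $\fn_j$. Let $D_j$ be the restriction of the Levi-Civita connection of $g$. By definition,
\[
\int_{U_j}p_1(g)=3\sigma(U_j)+\frac{\xi(\hat Y_j,\hat D_j)-\df(\hat Y_j/Y_j)}k.
\]
Compare $\hat D_j$ with the connection \eqref{e:adapted} built from $g_j'$ and $K_j$. We have $|\nabla^2K_j|\leq C|K_j|$ because $K_j$ is Killing. Together with \eqref{e:bounded}, this bounds the difference of the two connections and its first derivative. The area of $\hat Y_j$ tends to zero, so $\xi(\hat Y_j,\hat D_j)-\xi(\hat Y_j,K_j)\to0$ by \eqref{e:transgression}.
\end{proof}

\subsection{Infranilmanifolds}

Let $Y_0$ be a closed oriented infranil $3$-manifold. Let $\hat Y_0\to Y_0$ be the covering defined by the maximal nilpotent normal subgroup of $\pi_1(Y_0)$, and let $k$ be its degree.

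The manifold $\hat Y_0$ is the oriented boundary of a disc bundle over $T^2$. Let $n$ be the self-intersection number of the zero section. The group $H_1(\hat Y_0)$ determines $|n|$. If $n\neq0$, then $\hat Y_0$ has no orientation-reversing diffeomorphism, so the orientation determines the sign of $n$. By \eqref{e:residue}, the generator $K$ of any free circle action on $\hat Y_0$ satisfies
\begin{equation}\label{e:nil}
\xi(\hat Y_0,K)=n-3\sgn(n).
\end{equation}

\begin{definition}\label{d:xi}
We set $\xi(Y_0)=\frac1k\big(n-3\sgn(n)-\df(\hat Y_0/Y_0)\big)$.
\end{definition}

\begin{remark}
Consider the complement of a smooth anticanonical curve in a del Pezzo surface of degree $m$. Here $\chi=12-m$, $\sigma=m-9$, $k=1$ and $n=-m$. Thus $\xi=3-m$ and $2\chi+3\sigma+\xi=0$, as \eqref{e:B} predicts for the Tian--Yau metric.
\end{remark}

\section{Rigidity for infranil ends}\label{s:infranil}

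We are now ready to prove the first three theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{t:B}]
The energy is finite by Proposition~\ref{p:energy}. A complete Ricci-flat $4$-manifold with finite energy and Euclidean volume growth is ALE \cite{BKN}, and so has finite fundamental group at infinity. Since $\pi_1(Y_0)$ is infinite, \eqref{e:collapsed} holds. Choose $Y_j$ as in Proposition~\ref{p:types}.

The map $(q_j)_*:\pi_1(Y_j)\to\pi_1(Y_0)$ is onto, and its target is not virtually cyclic. So we are in one of the cases (a)--(c). Both groups are then torsion-free and polycyclic of Hirsch length $3$. The kernel is therefore finite, hence trivial, and $q_j$ is a homotopy equivalence of degree one. It is homotopic to a diffeomorphism, by \cite{LR} in case (a) and by \cite{Waldhausen} in cases (b) and (c).

Since $Y_j\to\cC$ is a homotopy equivalence, we have
\[
H_*(W_j,Y_j)\oplus H_*(V_j,Y_j)\cong H_*(\cC,Y_j)=0.
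\]
By excision $H_*(X,U_j)=0$. Hence $\chi(U_j)=\chi(X)$ and $\sigma(U_j)=\sigma(X)$. In particular, $e(g)=\chi(X)$ by \eqref{e:GB}.

Let $\hat Y_j\to Y_j$ be the covering which corresponds to $\hat Y_0\to Y_0$. We claim that some section $K_j$ of the lift of $\fn_j$ generates a free circle action on $\hat Y_j$.

In case (a), $\hat Y_j$ is a nilmanifold, and we take a primitive central circle. In cases (b) and (c), the orbits are $\pi_1$-injective. Since $\pi_1(\hat Y_j)$ is nilpotent, none of the lifted orbits is a Klein bottle. So $\hat Y_j$ is a torus bundle over a circle, and its monodromy is unipotent. A primitive lattice vector fixed by the monodromy gives $K_j$.

These fields satisfy \eqref{e:bounded}. By Lemma~\ref{l:limit} and \eqref{e:nil}, we get $p(g)=3\sigma(X)+\xi(Y_0)$. Now \eqref{e:B} follows from \eqref{e:ep}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Give $X_0$ its complex orientation, and orient $X$ by the homeomorphism. Theorem~\ref{t:B}, applied to the hyperk\"ahler metric on $X_0$, gives
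\begin{equation}\label{e:equality}
2\chi(X_0)+3\sigma(X_0)+\xi(Y_0)=0.
\end{equation}
If $g$ is not flat, a second application shows that $g$ has finite energy and $W^+\equiv0$. If $g$ is flat, both conclusions are trivial.

Suppose that $X$ is simply connected. Then $g$ is not flat, because $X$ is not homeomorphic to $\RR^4$. The flat bundle $\Lambda^+$ is trivial, so $(X,g)$ is a gravitational instanton. Its fundamental group at infinity is $\pi_1(Y_0)$, which is not virtually cyclic. So it is neither ALE nor ALF, and it has the same type as $X_0$ by Remark~\ref{r:types}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
For (1), the manifold is not aspherical, so it has no complete flat metric. By \eqref{e:equality}, the formula \eqref{e:B} for $W^+$ would have right hand side $-k<0$.

For (2), suppose that $X$ is homeomorphic to $X_0$ and has a complete Ricci-flat metric. By Theorem~\ref{t:A}, it is a gravitational instanton of the same type. Such an instanton is the complement of a fiber in a rational elliptic surface, by \cite{CCIII} in the ALG case and by \cite[Theorem~A]{CV} in the ALG$^*$ case.

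In the first case the Euler characteristic is $12(1-\beta)$, where $2\pi\beta$ is the cone angle at infinity. In the second case it is $6-\nu$, where the fiber has type $\mathrm I_\nu^*$. Thus $X$ and $X_0$ have the same $\beta$, or the same $\nu$. By \cite[Theorems~B and~D]{CV}, this parameter determines the diffeomorphism type. The converse is clear.
\end{proof}

\section{Uniqueness of the Atiyah--Hitchin metric}\label{s:AH}

When $Y_0$ is spherical, a degree one map $Y_j\to Y_0$ need not be a homotopy equivalence. To prove Theorem~\ref{t:D}, we supplement it with information about the short loops in $Y_j$.

\subsection{Short loops}

The next lemma is a localized form of Sormani's loops to infinity theorem \cite{Sormani}, and the proof follows her idea.

\begin{lemma}\label{l:loops}
Let $(X,g)$ be a complete non-flat Ricci-flat $4$-manifold, let $\gamma$ be a ray from $x_*$, and let $0<s<t$. Denote by $\Omega$ the component of $\{r>s\}$ containing $\gamma(t)$. Let $c$ be a loop at $\gamma(t)$ of length $|c|<2(t-s)$. Then for every $T$ and all large $R$, the loop at $\gamma(R)$ obtained by conjugating $c$ along $\gamma$ is homotopic in $\Omega$, with fixed base point, to a loop in $\{r>T\}$.
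\end{lemma}

\begin{proof}
Write $|c|=2(t-s)-2\delta$. Lift the conjugated loop to a path in the universal cover $\tilde\Omega$, with endpoints $y_R^\pm$. Their distance satisfies $D_R\leq2(R-s)-2\delta$. Any path between them of length at most $D_R+\delta$ therefore stays over $\{r\geq s+\delta/2\}$. This region is complete, so $y_R^-$ and $y_R^+$ are joined by a minimal geodesic.

If the lemma fails, then along a sequence $R\to\infty$ these geodesics contain points $x_R$ over $\{r\leq T\}$. After applying deck transformations, we may assume that $x_R\to x$. For $y\in B_{\delta/4}(x)$ and large $R$, we have $d(y_R^-,y)+d(y,y_R^+)<D_R+\delta$. So both distances are realized by geodesics in $\tilde\Omega$, and the Laplacian comparison theorem applies.

It follows that the functions $d(y_R^\pm,\cdot)-d(y_R^\pm,x_R)$ subconverge on $B_{\delta/4}(x)$ to superharmonic functions $b^\pm$. Their sum is nonnegative and vanishes at $x$, so it is identically zero and $b^+$ is harmonic. We have $|\nabla b^+|\leq1$, with equality at $x$. By the Bochner formula and the maximum principle, $\nabla b^+$ is parallel.

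Thus $g$ is locally the product of a line with a Ricci-flat $3$-manifold, and so it is flat on an open set. Since Einstein metrics are analytic, $g$ is flat, a contradiction.
\end{proof}

\subsection{Identification of the hypersurfaces}

From now on $(X,g)$ is as in Theorem~\ref{t:D}, so $Y_0=S^3/Q_8$, $\chi(X)=1$ and $b_2(X)=0$. The metric is not flat, since $X$ is not aspherical. It has finite energy by Proposition~\ref{p:energy}.

If $g$ had Euclidean volume growth, it would be ALE with group $\Gamma=Q_8$ \cite{BKN}. Nakajima's inequality \cite[Theorem~4.2]{Nakajima} states that
\[
2\big(\chi-|\Gamma|^{-1}\big)\geq3|\sigma+\eta(S^3/\Gamma)|.
\]
As $|\eta(S^3/Q_8)|=3/4$, this would give $7/4\geq9/4$. So \eqref{e:collapsed} holds, and we choose $Y_j$ as in Proposition~\ref{p:types}.

\begin{proposition}\label{p:Q8}
We have $e(g)=1$, and $\pi_1(Y_j)\cong Q_8$ for large $j$.
\end{proposition}

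\begin{proof}
We fix a large $j$ and drop it from the notation.

\emph{Step 1: loops in an orbit.} Let $O\subset Y$ be a generic orbit. We claim that a loop in $O$ which is null-homotopic in $\cC$ is null-homotopic in $V$.

We measure distances using $g_j$. Choose $s$ with $\Sigma\subset\{r<s\}$, and a ray $\gamma$ from $x_*$. Consider the segment of $\gamma$ from its last point on $Y$ to $\gamma(2s)$. Near each point of this segment, the generic orbits in $V$ form a connected family. So $O$ is isotopic in $V$ to a generic orbit $O'$ passing arbitrarily close to $\gamma(2s)$.

Since $O'$ has small intrinsic diameter, $\pi_1(O')$ is generated by short loops. By Lemma~\ref{l:loops}, its image in $\pi_1(V)$ is contained in the image of $\pi_1(Y_0\times[T,\infty))$, for large $T$ and with base points joined along $\gamma$. The latter group maps isomorphically onto $\pi_1(\cC)$, which proves the claim.

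\emph{Step 2: homology.} Regard the universal cover $S^3\times[0,\infty)$ of $\cC$ as the complement of an open ball in $\RR^4$. Let $\hat Y$ and $\hat V$ be the preimages of $Y$ and $V$, and let $\hat U$ be the closure of $\RR^4\setminus\hat V$. The group $Q_8$ acts on all of these sets.

Since $\pi_1(Y)\to Q_8$ is onto, $\hat Y$ is connected. With its lifted orbits, it is again of one of the types (a)--(e). As in \cite{Hantzsche}, the Mayer--Vietoris sequence and duality give
\begin{equation}\label{e:MV}
H_1(\hat Y)\cong H_1(\hat U)\oplus H_1(\hat V),\qquad H_1(\hat V)\cong H^2(\hat U),\qquad H_3(\hat U)=0.
\end{equation}
In particular, $H_1(\hat U)$ and $H_1(\hat V)$ have isomorphic torsion subgroups. By \eqref{e:GB}, $\chi(W)=e(g)-1$ is a nonnegative integer. Also,
\[
1-b_1(\hat U)+b_1(\hat V)=\chi(\hat U)=1+8\chi(W).
\]

Let $\hat O$ be a component of the preimage of $O$, and let $P$ be the cokernel of $H_1(\hat O)\to H_1(\hat Y)$. By Step~1 and \eqref{e:MV}, the group $G=H_1(\hat V)$ is a quotient of $P$. According to the type of $\hat Y$, the group $P$ is trivial in case (a), $\ZZ$ in case (b), $\ZZ_2\oplus\ZZ_2$ in case (c), and finite in cases (d) and (e). So $b_1(\hat V)\leq1$, and this forces $\chi(W)=0$. We conclude that $e(g)=1$ and
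\begin{equation}\label{e:double}
H_1(\hat Y)\cong G\oplus G.
\end{equation}

\emph{Step 3: $\hat Y$ is not aspherical.} In case (a), \eqref{e:double} would make $\pi_1(\hat Y)$ perfect. But this group is solvable and non-trivial.

In case (c), $H_1(\hat Y)$ would have exponent $2$. Let $a_i,b_i\in H_1(\hat O)$ be the classes of the $x$- and $y$-circles in the two copies of $\cK$. Then $H_1(\hat Y)$ is obtained from $H_1(\hat O)/(2b_1,2b_2)$ by adjoining elements $u_i$ with $2u_i=a_i$. It has at least $16$ elements and is generated by $u_1,b_1,u_2$. So it cannot have exponent $2$.

In case (b), $G$ is cyclic and $b_1(\hat Y)\geq1$, so $H_1(\hat Y)\cong\ZZ^2$. The monodromy is then conjugate to $\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$, and $H=\pi_1(\hat Y)$ is the integral Heisenberg group. Choose generators $x,y$ of $H$ which lift generators of the two summands in \eqref{e:MV}. The group $Q_8$ preserves these summands, so it acts on $H_1(\hat Y)$ by diagonal matrices.

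The centralizer $L$ of $H$ in $\pi_1(Y)$ is torsion-free and contains $\langle[x,y]\rangle$ with finite index. Hence $L\cong\ZZ$. Suppose that some $w\in\pi_1(Y)$ acts by $\mathrm{diag}(1,-1)$. Every automorphism of $H$ which is trivial on $H_1$ is inner. After multiplying $w$ by an element of $H$, we may therefore assume that $wxw^{-1}=x$ and $wyw^{-1}=y^{-1}$. Then $w^2\in L$, while $w$ inverts $[x,y]$ and hence all of $L$. This gives $w^4=1$, which is impossible. The same argument excludes $\mathrm{diag}(-1,1)$.

So every element acts by $\pm I$, and $L$ is central in $\pi_1(Y)$. Then $LH/H$ is a central subgroup of index at most $2$ in $Q_8$, which is again impossible.

\emph{Step 4: conclusion.} We now know that $\pi_1(Y)$ is virtually cyclic, so $Y$ is of type (d) or (e). If $\pi_1(Y)$ were infinite, it would be $\ZZ$ or $\ZZ_2*\ZZ_2$, and neither maps onto $Q_8$. Thus $Y$ is a spherical space form.

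A Sylow $2$-subgroup of $\pi_1(Y)$ is cyclic or generalized quaternion, and it maps onto $Q_8$. So it has order $8$. Therefore $\pi_1(\hat Y)$ has odd order, and a group of odd order acting freely and linearly on $S^3$ is cyclic. By \eqref{e:double}, it is trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{t:D}}

We first describe $Y_j$, together with a flow satisfying \eqref{e:bounded}.

In case (d), $Y_j$ is the union of $\cK$ and a solid torus, since its fundamental group is not cyclic. In the coordinates of \eqref{e:K}, the fields $\partial_x$ and $\pm\partial_y$ extend over $Y_j$ as local sections of $\fn_j$. They are eigenvectors, with eigenvalues $1$ and $-1$, of the monodromy of $\fn_j$ around a loop of bounded length. This monodromy is uniformly bounded in the norm $|K|+|\nabla K|$, by the transport equation for Killing fields.

After normalization, the two fields therefore subconverge to linearly independent elements of $\fg$. These can vanish only over the point of $\Sigma$ which corresponds to the core of the solid torus. They cannot both vanish there, since all orbits have positive dimension. So one of $\partial_x$ and $\pm\partial_y$ is a flow $K_j$ satisfying \eqref{e:bounded}.

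In case (e), let $K_j$ be the flow along the fibers. The fundamental group of the base orbifold is a quotient of $Q_8$ by a cyclic subgroup, and $Y_j$ is not a lens space. So the base is $S^2(2,2,2)$ or $\RP^2$. Removing a fibered solid torus leaves the oriented Seifert manifold over $D^2(2,2)$ or over the M\"obius band. These are both $\cK$, fibered by $\partial_x$ and by $\pm\partial_y$ respectively. We thus have the same description as in case (d).

Let $\alpha a+\beta b$ be the meridian of the solid torus, where $a$ and $b$ are the classes of the $x$- and $y$-circles. Then $H_1(Y_j)$ has order $4|\alpha|$ and $\pi_1(Y_j)$ has order $4|\alpha\beta|$. By Proposition~\ref{p:Q8}, $|\alpha|=1$ and $|\beta|=2$. Hence the orbits of $\pm\partial_y$ make $Y_j$ a circle bundle over $\RP^2$ with Euler number $\pm2$. Let $N$ be the associated disc bundle. It has signature zero, and both fields extend to Killing fields on $N$.

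The extension of $\pm\partial_y$ vanishes exactly on the zero section, so \eqref{e:residue} gives $\xi=\pm2$. The field $\partial_x$ covers a rotation of $\RP^2$, which has one fixed point. Its extension has a single isolated zero, so $\xi=\lambda+\lambda^{-1}$ for some real $\lambda\neq0$. In both cases $|\xi(Y_j,K_j)|\geq2$.

Since $b_2(X)=0$, the intersection form of $U_j$ vanishes. Lemma~\ref{l:limit} with $k=1$ now gives
\[
|p(g)|\geq2=2e(g).
\]
So $g$ is half-flat, and we orient $X$ so that $\Lambda^+$ is flat.

The holonomy of $\Lambda^+$ is a homomorphism from $\pi_1(X)=\ZZ_2$ to $SO(3)$. If it were non-trivial, then $w_2(X)=w_2(\Lambda^+)$ would be the square of the generator of $H^1(X;\ZZ_2)$, which is non-zero because $X\simeq\RP^2$. But $w_2$ is a topological invariant, and it vanishes for the Atiyah--Hitchin manifold. Hence $g$ is hyperk\"ahler.

By \cite[Theorem~1.2]{SZ} and \eqref{e:collapsed}, and since the cross-section is $S^3/Q_8$, the metric is ALF of dihedral type. As $\chi(X)=1$, the type is $D_0$. Chen--Chen proved that every ALF-$D_0$ gravitational instanton is a multiple of the Atiyah--Hitchin metric \cite{CCII}, and this completes the proof. \qed

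\end{document}
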